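\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\T{\mathbb{T}}
\def\D{\mathbb{D}}
\def\e{\mathbf{e}}
\def\one{\mathbf{1}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\fS{\mathfrak{S}}
\def\eps{\varepsilon}

\begin{document}

\title{Linear systems of bijections, toroidal queens, and transversals of Latin squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n$ coprime to $6$ we show that there are $(e^{-3/2}+O(1/n))\,n!^3/n^{2n-3}$ ways to place $n$ nonattacking queens on an $n\times n$ toroidal board. More generally we count the solutions in bijections of linear systems of any finite complexity, and the difference matrices with a fixed number of rows over any finite group. We also show that every Latin square of order $n$ has $(e^{-1/2}+o(1))\,n!^2/n^{n-2}$ partial transversals with $n-1$ cells. It follows that no Latin square has more than $(e^{-1/2}+o(1))\,n!^2/n^{n-1}$ transversals, which is sharp. The proof is a circle method that does not use a Fourier expansion.
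\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $s_n$ be the number of pairs of bijections $\pi_1,\pi_2\colon\{1,\dots,n\}\to\Z/n\Z$ whose sum is a bijection. Eberhard, Manners and Mrazovi\'c~\cite{EMM19} proved that for odd $n$
\begin{equation}\label{emm}
s_n=(e^{-1/2}+o(1))\,n!^3/n^{n-1}.
\end{equation}
This counts the solutions of one linear equation in bijections. After division by $n!$ it also counts the transversals of one Latin square. In this paper we pass to general linear systems and to general Latin squares.

The formula~\eqref{emm} has since been extended to abelian groups of even order~\cite{Ebe17}, to all groups, with lower-order terms~\cite{EMM22}, and to quasirandom Latin squares~\cite{EMM23}. These results concern a single equation. The simplest system beyond the reach of Fourier analysis, put forward as a problem in~\cite{EMM19}, asks that $\pi_1,\pi_2,\pi_1+\pi_2,\pi_1-\pi_2$ all be bijections. It has $n!\,T(n)$ solutions, where $T(n)$ is the number of ways to place $n$ nonattacking queens on the $n\times n$ torus. P\'olya~\cite{Pol18} showed that $T(n)>0$ exactly when $n$ is coprime to $6$. For such $n$ the best estimate known is $T(n)=((1+o(1))n/e^3)^n$. The upper bound is due to Luria~\cite{Lur17}, and the lower bound to Bowtell and Keevash~\cite{BK21}, who used absorption. This leaves a factor $e^{o(n)}$ undetermined, and we determine it.

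\begin{theorem}\label{queens}
If $n$ is coprime to $6$ then
\[
T(n)=(e^{-3/2}+O(1/n))\,n!^3/n^{2n-3}.
\]
\end{theorem}

Here is a heuristic explanation. Four independent random functions are all bijections with probability $(n!/n^n)^4$. The forms $x,y,x+y,x-y$ satisfy two linear relations and one quadratic relation, and each raises this probability by a factor $n$. Moreover two random queens are nonattacking with probability $(1-1/n)(1-3/n)$, which is about $1-3/n^2$ times $(1-1/n)^4$. Over all pairs this suggests the factor $e^{-3/2}=0.223\ldots$. For $n=29$ and $n=31$ the known values~\cite{OEIS} give $T(n)n^{2n-3}/n!^3\approx0.24$.

Theorem~\ref{queens} and~\eqref{emm} are both cases of the next result.

\begin{theorem}\label{linear}
Let $\psi_1,\dots,\psi_k$, where $k\geq3$, be integer linear forms in $d$ variables, no two proportional. Put
\[
D=\sum_{r=1}^{k-2}\bigl(k-\dim\operatorname{span}_{\mathbb Q}(\psi_1^r,\dots,\psi_k^r)\bigr),\qquad \theta_0=\frac12\sum_W\binom{k_W-1}{2},
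\]
where $W$ runs over the planes spanned by two of the forms and $k_W$ is the number of forms in $W$. There is an integer $N\geq1$ such that, for $n$ coprime to $N$, the number of $d$-tuples of functions $\{1,\dots,n\}\to\Z/n\Z$ at which every $\psi_j$ evaluates to a bijection is
\[
(e^{-\theta_0}+O(1/n))\,n^{D+dn}\,(n!/n^n)^k.
\]
If $d=2$ then $D=2\theta_0=\binom{k-1}2$, and one can take $N=(k-1)!\prod_{i<j}|\det(\psi_i,\psi_j)|$.
\end{theorem}

The method also applies to nonabelian groups. Let $G$ be a group of order $n$. A \emph{difference matrix} with $r$ rows is an $r$-tuple of functions $x_i\colon\{1,\dots,n\}\to G$ such that $x_ix_j^{-1}$ is a bijection whenever $i<j$. One exists if and only if $G$ has $r-2$ pairwise orthogonal orthomorphisms. For $r\geq3$ it is necessary that the Sylow $2$-subgroups of $G$ be trivial or noncyclic~\cite{HP55}. The case $r=3$ of the following theorem is the asymptotic Hall--Paige theorem of~\cite{EMM22}; see~\cite{MP22} for another proof of existence in that case.

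\begin{theorem}\label{difference}
Fix $r\geq3$. If $G$ has order $n$ and its Sylow $2$-subgroups are trivial or noncyclic, then the number of difference matrices over $G$ with $r$ rows is
\[
\bigl(e^{-\binom r3/2}+O(1/n)\bigr)\,|G^{\mathrm{ab}}|^{\binom{r-1}2}\,n^{rn}\,(n!/n^n)^{\binom r2}.
\]
\end{theorem}

Now consider an arbitrary Latin square of order $n$. Taranenko~\cite{Tar15} and Glebov and Luria~\cite{GL16} showed that it has at most $((1+o(1))n/e^2)^n$ transversals. It may have none, and even for odd $n$ it may have exponentially fewer than this~\cite{Lur26}. On the other hand Montgomery~\cite{Mon23} proved that for large $n$ it has a partial transversal with $n-1$ cells. We show that the number of these is asymptotically the same for all squares. The proof is independent of Montgomery's.

\begin{theorem}\label{latin}
Every Latin square of order $n$ has
\[
(e^{-1/2}+O(n^{-1/2}))\,n!^2/n^{n-2}
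\]
partial transversals with $n-1$ cells. Consequently it has at most $(e^{-1/2}+O(n^{-1/2}))\,n!^2/n^{n-1}$ transversals.
\end{theorem}

By Theorem~\ref{difference} with $r=3$, suitable abelian groups attain the second bound whenever $n\not\equiv2\pmod4$. We do not determine the maximum for the other $n$, and we do not prove Ryser's conjecture that squares of odd order have a transversal.

Several ingredients have earlier sources. Our singular series is a version of the sparse expansion in~\cite{EMM22,EMM23}. Lemma~\ref{bregman} is the random-order argument of Radhakrishnan~\cite{Rad97}, in the form used in~\cite{GL16,Lur17}. Counting dual functions by sampling resembles an argument of Conlon and Gowers~\cite{CG16}. Our use of that count follows the theory of nonlinear large deviations~\cite{CD16}, and Lemma~\ref{toeplitz} is in the spirit of the product-state approximations of Brand\~ao and Harrow~\cite{BH16}. The only higher-order Fourier analysis we need is a theorem of Eisner and Tao~\cite{ET12}.

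\emph{Notation.} In Sections~\ref{outline}--\ref{minor}, constants $c,C>0$ and those implicit in $O$, $\ll$ and $\asymp$ depend only on $k$ unless we indicate otherwise. The number $\delta>0$ is fixed and sufficiently small in terms of $k$, and $n$ is large in terms of $\delta$. Terms $o(1)$ tend to zero as $n\to\infty$ with $k$ and $\delta$ fixed, uniformly in all other data. Averages and norms of functions on a finite set refer to the uniform probability measure. We write $\T$ for the unit circle, $\D$ for the closed unit disc, and $(n)_i=n(n-1)\cdots(n-i+1)$.

\section{Outline of the proof}\label{outline}

Fix $k\geq3$, and let $V$ be the disjoint union of \emph{parts} $V_1,\dots,V_k$ of size $n$. An \emph{edge} $\e$ consists of one vertex $\e_j$ from each part. For $U\subset\{1,\dots,k\}$ put $\e_U=\{\e_j:j\in U\}$. Throughout, $\lambda$ is a probability measure on edges which is \emph{pairwise uniform}: any two vertices from different parts lie in a random edge with probability $n^{-2}$. We wish to estimate the probability $\Pi(\lambda)$ that $n$ independent random edges partition $V$.

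For $z\in\C^V$ let $z_j$ be its restriction to $V_j$, and let $z^B=\prod_{v\in B}z(v)$. Put
\[
\Lambda(z)=\sum_\e\lambda(\e)z^\e,\qquad J(z)=\prod_{j=1}^k\E z_j,\qquad E=\Lambda-J.
\]
A \emph{character} is a $\gamma\in\T^V$ with $\gamma^\e=1$ on the support of $\lambda$. Let $\Gamma$ be the group of characters modulo those that are constant on each part. Clearly $\Pi(\lambda)=0$ unless $\gamma^V=1$ for every character, in which case we call $\lambda$ \emph{admissible}. A family of measures is \emph{stable} if for every $\kappa>0$ there is an $\eta>0$ such that, for each measure in the family,
\[
y\in\D^V,\quad|\Lambda(y)|\geq1-\eta\quad\Longrightarrow\quad|J(\bar\gamma y)|\geq1-\kappa\ \text{ for some character }\gamma.
\]
Finally, for independent $\e,\e'$ with law $\lambda$, define the bounded quantity
\[
\theta=\frac{n^2}2\sum_{|U|\geq3}(-1)^{|U|+1}\,\P(\e_U=\e'_U).
\]

\begin{theorem}\label{general}
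For admissible $\lambda$ in a stable family,
\[
\Pi(\lambda)=(e^{-\theta}+O(1/n))\,|\Gamma|\,(n!/n^n)^k,
\]
where the implied constant depends on the family.
\end{theorem}

Stability cannot be omitted. Mixing a tiny multiple of the uniform measure into $\lambda$ makes $\Gamma$ trivial and barely changes $\Pi(\lambda)$. However, our main decomposition, Theorem~\ref{decomposition}, holds for every $\lambda$.

\subsection{Preliminaries on $\Lambda$}
We say that a polynomial has \emph{degree $r$} if it is homogeneous of degree $r$ in the variables of each part. For $P$ of degree $n$ put
\[
\langle P\rangle=(n^n/n!)^k\,[z^V]P,
\]
where $[z^V]$ extracts a coefficient. Thus $\langle J^n\rangle=1$ and $\Pi(\lambda)=\langle\Lambda^n\rangle(n!/n^n)^k$. We write $P\preceq P'$ if the modulus of each coefficient of $P$ is at most the corresponding coefficient of $P'$.

\begin{lemma}\label{local}
Suppose $|y|\leq2$ pointwise, and let $\sigma=\max_j\|y_j-\E y_j\|_2$. Then $|E(y)|\ll\sigma^3$. If also $\|y_j\|_2\leq1$ for all $j$, and $u\in\T^V$ satisfies $\Lambda(u)=1-\eps$ with $\eps\geq0$, then with $x=1-|J(y)|$ we have
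\[
|\Lambda(uy)-J(y)|\ll x^{3/2}+\sqrt{\eps x}+\eps.
\]
\end{lemma}
\begin{proof}
Write $y_j=\E y_j+f_j$ and expand $\Lambda(y)$. The term with no $f_j$ is $J(y)$, and the terms with one or two vanish by pairwise uniformity. The rest are $O(\sigma^3)$, since Cauchy--Schwarz and pairwise uniformity give
\[
\E|f_1(\e_1)f_2(\e_2)f_3(\e_3)|\leq\|f_1\|_2\|f_2\|_2\|f_3\|_2.
\]
Under the further hypotheses $\sigma^2\leq1-|J(y)|^2\leq2x$. Now use
\[
\Lambda(uy)-\Lambda(y)=-\eps J(y)+\E(u^\e-1)(y^\e-J(y)),
\]
together with $\E|u^\e-1|^2=2\eps$ and $\E|y^\e-J(y)|^2\ll\sigma^2$.
\end{proof}

In particular there is a constant $x_0\in(0,1)$ such that, in the same notation,
\begin{equation}\label{quarter}
|\Lambda(uy)-J(y)|\leq x/4+O(\eps)\qquad\text{if }x\leq x_0.
\end{equation}

\subsection{Peaks}
For $u\in\T^V$ and $y\in\D^V$ put $x_u(y)=1-|J(\bar uy)|$. In terms of the pseudometric $d(y,y')=\max_j\min_{\alpha\in\T}\|y_j-\alpha y'_j\|_2$ we have
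\[
d(u,y)^2/2\leq x_u(y)\leq k\,d(u,y).
\]
Fix a small constant $\eps_0$, and consider the set of $u\in\T^V$ with $|\Lambda(u)|\geq1-\eps_0$. By~\eqref{quarter}, any two points $u,u'$ of this set have either $x_u(u')=O(\eps_0)$ or $x_u(u')>x_0$. So the set falls into finitely many compact clusters, of diameter $O(\sqrt{\eps_0})$ and at mutual distances exceeding $x_0/k$.

In each cluster choose a point $u$ maximizing $|\Lambda|$, and rotate $u_1$ so that $\Lambda(u)=1-\eps(u)$ is positive. In the cluster of the constant vector $\one$, choose $\one$. We call these points \emph{peaks}, and $\eps(u)$ the \emph{defect} of $u$. With $x_1=x_0^2/8k^2$, say that $y\in\D^V$ is \emph{near} $u$ if $x_u(y)\leq x_1$. No point is near two peaks. Also, for $\eta\leq\eps_0/(k+1)$,
\begin{equation}\label{nearpeak}
|\Lambda(y)|\geq1-\eta\quad\Longrightarrow\quad y\text{ is near a peak of defect at most }(k+1)\eta.
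\end{equation}
Indeed $\E|y_j|\geq1-\eta$, so $y$ is within $\eta$, in $L^1$ on each part, of some $y'\in\T^V$. Then $|\Lambda(y')|\geq1-(k+1)\eta$, and the peak in the cluster of $y'$ will do.

Given a peak $u$ of defect $\eps$, put $w(v)=\E(u^\e\mid v\in\e)$. Rotating the single coordinate $u(v)$ cannot increase $|\Lambda(u)|$, so $w(v)$ is real and $0\leq w(v)\leq1$. The mean of $w$ on each part is $1-\eps$. Define
\[
J_u(z)=(1-\eps)^{1-k}\prod_j\E(w_j\bar u_jz_j)=(1-\eps)^{1-k}\prod_j\Lambda(u_1,\dots,z_j,\dots,u_k),
\]
and $E_u=\Lambda-J_u$. Thus $J_\one=J$, and $J_u$ agrees with $\Lambda$ to first order at $u$. We have $J_u\preceq(1+O(\eps))J$, and
\begin{equation}\label{tangent}
J_u(uy)=J(y)+O(\eps)\qquad\text{for }|y|\leq2.
\end{equation}

\subsection{The decomposition}
Let $\ell\in\{0,1\}$; the case $\ell=1$ will count partial transversals. Put $I=\lfloor\delta^{10}n\rfloor$. The contribution of a peak is obtained by truncating the binomial expansion of $\Lambda^{n-\ell}=(J_u+E_u)^{n-\ell}$:
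\[
\fS_\ell(u)=\sum_{i\leq I}\binom{n-\ell}i\langle J_u^{n-\ell-i}E_u^iJ^\ell\rangle.
\]

\begin{theorem}\label{decomposition}
For each sufficiently small $\delta$ there is a $c_\delta>0$ such that, for every pairwise uniform $\lambda$,
\[
\langle\Lambda^{n-\ell}J^\ell\rangle=\sum_{u\colon\eps(u)\leq\delta^{15}}\fS_\ell(u)+O(e^{-c_\delta n}).
\]
\end{theorem}

The terms $\fS_\ell(u)$ are the major arcs, and we evaluate them in Section~\ref{major}. The proof of Theorem~\ref{decomposition} has three steps.
\begin{itemize}
\item We build up a product of degree $n$ one block at a time, discarding monomials that are not multilinear. Halfway through, multiplication by a short block is controlled by the size of that block on the polydisc (Section~\ref{middle}).
\item The factors before and after the block are essentially positive, and an entropy bound handles them with little loss (Section~\ref{entropy}).
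\item These two estimates allow us to separate the peaks, and to bound the remainder in a Taylor expansion at each peak (Section~\ref{minor}). Both errors are exponentially small, so losses of $e^{o(n)}$ do no harm.
\end{itemize}

\section{Major arcs}\label{major}

Fix a peak $u$ of defect $\eps$. Define a linear functional on polynomials by $\cL(z^B)=\prod_{v\notin B}w(v)$ for $B\subset V$, and $\cL=0$ on all other monomials. For $P$ of degree $i$, extracting the coefficient gives
\begin{equation}\label{sparse}
\langle J_u^{n-i}P\rangle=\bar u^V(1-\eps)^{(1-k)(n-i)}\bigl(n^i/(n)_i\bigr)^k\,\cL(P(uz)).
\end{equation}
In the variables $y=z-\one$ we have
\begin{equation}\label{umbral}
\cL\Bigl(\prod_vy(v)^{d_v}\Bigr)=\prod_v(-1)^{d_v}(w(v)-d_v).
\end{equation}

We will meet lists of independent random subsets of $V$, and we bound probabilities for them by the following device. Suppose that, for each order of exposing $i$ sets, we give each set a weight whose conditional mean, given the earlier sets, is at most $C$. Then the product of the weights has mean at most $C^i$. Now average over all orders. \emph{An event on which this averaged product is at least $W$ has probability at most $C^i/W$.}

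Given an order, let $a(f)$ be the number of vertices of $f$ that lie in earlier sets, capped at $2$. Suppose $|f|\geq3$ and every vertex of $f$ lies in another set of the list. Then, in a uniformly random order,
\begin{equation}\label{cost}
\E a(f)\geq1,\quad\text{and}\quad\E a(f)\geq7/6\ \text{ if $f$ meets at least two other sets.}
\end{equation}
To see this, suppose first that some other set $f'$ contains two vertices of $f$. It precedes $f$ with probability $1/2$. If a further set $f''$ meets $f$, then the order $f'',f,f'$ has probability $1/6$. If there is no such $f'$, then three vertices of $f$ lie in three different sets, and $\E a(f)\geq(0+1+2+2)/4$.

\begin{proposition}\label{singular}
We have $\fS_\ell(\one)=e^{-\theta}+O_\delta(1/n)$.
\end{proposition}
\begin{proof}
Here $w=1$, and~\eqref{sparse} gives
\[
\fS_\ell(\one)=\sum_{i\leq I}(1+O(C^i/n))\frac{n^i}{i!}\cL(E^i).
\]
By pairwise uniformity $E(\one+y)=\sum_{|U|\geq3}(\E y^{\e_U}-\E y^{\e^*_U})$, where $\e$ has law $\lambda$ and $\e^*$ is a uniform edge. So $\cL(E^i)$ is a signed sum of at most $C^i$ expectations of $\cL(y^{f_1}\cdots y^{f_i})$. In each, the $f_l$ are independent, pairwise uniform random sets occupying at least three specified parts. By~\eqref{umbral} the integrand has modulus at most $C^i$. It vanishes unless the outcome is \emph{closed}, meaning that no vertex is covered exactly once. Call two sets \emph{twins} if they are equal and meet no other set.

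Consider closed outcomes in which exactly $b\geq1$ sets have no twin. Give a set $f$ the weight $n^2/i$ if it equals an earlier set, and $(n/i)^{a(f)}$ otherwise. Pairwise uniformity shows that the conditional means are $O(1)$. In every order, each pair of twins contributes $n^2/i$.

A twinless set that meets only one other set is contained in it, and that other set meets at least two. Each set contains at most $k/3$ sets of the former kind, since these are disjoint. Hence at least $b/k$ twinless sets meet two or more sets. By~\eqref{cost}, the sum of $a(f)$ over the twinless sets has mean at least $b+b/6k$. This sum is an integer at most $2b$, so it is at least $b+\lceil b/6k\rceil$ with probability at least $1/(12kb)$. The outcomes in question therefore have probability at most
\[
C^i(i/n^2)^{(i-b)/2}(i/n)^{b+\lceil b/6k\rceil}.
\]
They contribute at most $C^ii^{-(i-b)/2}(i/n)^{\lceil b/6k\rceil}$ to $\fS_\ell(\one)$. This is at most $C^ii^{-i/4}(i/n)$ if $b<i/2$, and at most $C^i\delta^{10(i/12k-1)}(i/n)$ otherwise. The sum over $1\leq b\leq i\leq I$ is $O_\delta(1/n)$.

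In the remaining outcomes all sets have twins, so $i$ is even, and the integrand is the product of $(-1)^{|f|}$ over the pairs. Fix one of the $(i-1)!!$ pairings of the indices. If we drop the condition that different pairs be disjoint, the signed sum becomes exactly $\cL(E^2)^{i/2}$. Two sets coincide with probability at most $n^{-2}$, and they coincide and contain a given vertex with probability at most $n^{-3}$. So dropping the condition causes an error of at most $C^in^{-i-1}$ for each pairing, and $O(1/n)$ in all. Thus
\[
\fS_\ell(\one)=\exp\bigl(n^2\cL(E^2)/2\bigr)+O_\delta(1/n).
\]
Finally, $\cL(E^2)=\sum_{|U|\geq3}(-1)^{|U|}\bigl(\P(\e_U=\e'_U)-n^{-|U|}\bigr)=-2\theta/n^2+O(n^{-3})$.
\end{proof}

The rest of this section is needed only for Theorem~\ref{latin}.

\begin{lemma}\label{welch}
Let $k=3$ and $0\leq\eps\leq\delta^{15}$. Distinct peaks $u,u'$ of defect at most $\eps$ satisfy $|\E u_j\bar u'_j|\leq8\eps$ for each $j$. There are at most $2ne^{\eps n/10}$ such peaks.
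\end{lemma}
\begin{proof}
Put $b_j=\E u_j\bar u'_j$, $\omega=u^\e$ and $\omega'=\bar u'^{\,\e}$. From
\[
\omega\omega'-1=(\omega-1)+(\omega'-1)+(\omega-1)(\omega'-1)
\]
we see that $\E(\omega\omega'\mid\e_1)$ is within $4\eps$ of $1$ in $L^1$. Multiplying by $\bar u(\e_1)u'(\e_1)$ and averaging gives $|b_2b_3-\bar b_1|\leq4\eps$, and likewise for the other indices. So $\alpha=\max|b_j|$ satisfies $\alpha\leq\alpha^2+4\eps$, whence $\alpha\leq8\eps$ or $\alpha\geq1-8\eps$. The second case gives $|b_1b_2b_3|\geq1-20\eps$, contradicting $x_u(u')>x_0$.

For the count we use Welch's argument~\cite{Wel74}. Put $r=\max(1,\lceil1000\eps^2n\rceil)$. The $N$ unit vectors $u_1^{\otimes r}$ lie in a space of dimension $R=\binom{n+r-1}r\leq(e(1+n/r))^r$. Their Gram matrix has trace $N$ and rank at most $R$, so $N^2/R\leq N+N^2(8\eps)^{2r}$. Since $R(8\eps)^{2r}\leq1/2$, we get $N\leq2R$. If $r=1$ then $R=n$. Otherwise $\log R\ll\eps^2n\log(1/\eps)$, so $R\leq e^{\eps n/10}$.
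\end{proof}

\begin{proposition}\label{otherpeaks}
If $k=3$ and $u\neq\one$ is a peak of defect $\eps\leq\delta^{15}$, then $|\fS_1(u)|\ll n^{-3/2}e^{-\eps n/3}$.
\end{proposition}
\begin{proof}
The polynomial $E_u(u(\one+y))$ has no constant or linear terms in $y$. Its cubic part is $\preceq\Lambda+2J$. The coefficient of $y(v)y(v')$, for $v,v'$ in different parts, is $n^{-2}K(v,v')$, where
\[
K(v,v')=\E(u^\e\mid v,v'\in\e)-w(v)w(v')/(1-\eps).
\]
We have $|K|\leq3$ and $\E|K|\ll\sqrt\eps$. Also $J(u(\one+y))=\prod_j(\E u_j+\E u_jy_j)$, and $|\E u_j|\leq8\eps$ by Lemma~\ref{welch}. Since $w\leq e^{-(1-w)}$, the modulus of~\eqref{umbral} is at most
\[
C^{\sum d_v}e^{-3\eps n}\prod_{v\colon d_v=1}(1-w(v)).
\]

It follows that $|\cL((E_u^iJ)(uz))|\leq C^{i+1}e^{-3\eps n}\max\eps^{3-b}\,\P(\text{success})$, where the maximum is over experiments of the following kind. Take $i$ independent pairwise uniform sets of size $2$ or $3$, and $b\leq3$ independent uniform singletons in different parts. Independently \emph{mark} each vertex $v$ of each set with probability $1-w(v)$, and make each $2$-set \emph{live} with probability $|K|/3$. Success means that all $2$-sets are live and every vertex covered just once is marked.

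Put $h=\eps+(i+1)/n$. In a given order, call a vertex of a set \emph{paid} if it is marked or lies in an earlier set. Given the earlier sets, the vertex in a specified part is paid with probability at most $h$, and those in two specified parts with probability at most $h^2$. Give a set the weight $h^{-a}$, where $a$ is its number of paid vertices capped at $2$, with two exceptions. A live $2$-set with no paid vertex has weight $h^{-1/2}$. A $3$-set equal to an earlier set has weight $n^2/(i+1)\geq h^{-2}$. All conditional means are $O(1)$.

Fix a successful outcome and order the sets at random. Each vertex is paid with probability at least $1/2$. We bound the geometric mean of each weight from below.
\begin{itemize}
\item For a singleton it is at least $h^{-1/2}$.
\item For a $2$-set it is at least $h^{-7/6}$. Indeed, if one vertex is marked or lies in two other sets, then $\E a\geq2/3+1/2$. Otherwise $\E a=1$, and no vertex is paid with probability at least $1/3$.
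\item A $3$-set with a marked vertex has $\E a\geq3/2$. By~\eqref{cost}, one with no marked vertex either has $\E a\geq7/6$ or equals another set. So the geometric mean is at least $\min(h^{-7/6},n/\sqrt{i+1})$.
\end{itemize}
By Jensen's inequality and the device above,
\[
\eps^{3-b}\,\P(\text{success})\leq C^{i+1}h^{3/2}\bigl(h^{7/6}+\sqrt{i+1}/n\bigr)^i.
\]
Since $h\leq(i+1)(\eps+1/n)$, formula~\eqref{sparse} now gives
\[
|\fS_1(u)|\ll\frac{(\eps+1/n)^{3/2}e^{-3\eps n}}{(1-\eps)^{2n}}\sum_{i\leq I}\frac{(Cn)^i}{i!}\bigl(\eps^{7/6}+(i/n)^{7/6}+\sqrt i/n\bigr)^i.
\]
The sum is $\ll\exp(O(\eps^{7/6}n))$. So the right side is $\ll(\eps+1/n)^{3/2}e^{-\eps n/2}$, which suffices.
\end{proof}

\section{Cancellation in the middle layer}\label{middle}

For $f\colon V_j\to\C$ define the \emph{cut norm}
\[
\|f\|_\Box=\max_{y\in\D^V}|\Lambda(y_1,\dots,y_{j-1},f,y_{j+1},\dots,y_k)|\leq\|f\|_1,
\]
and for $z\in\C^V$ put $\|z\|_\Box=\max_j\|z_j\|_\Box$. On the set $|z|\leq2$, the forms $\Lambda$ and $J_u$ are $O(1)$-Lipschitz for the cut norm.

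\begin{lemma}\label{cells}
The polydisc $\D^{V_j}$ can be partitioned into $e^{o(n)}$ Borel cells, each of cut diameter $o(1)$. There are at most $e^{o(n)}$ peaks.
\end{lemma}
\begin{proof}
We have $\|f\|_\Box=\max_g|\E fg|$, where $g$ runs over the \emph{dual functions} $g(v)=\E(y^{\e\setminus\{v\}}\mid\e_j=v)$ with $y\in\D^V$. Given $y$, let $B$ contain each vertex independently with probability $q=n^{-1/k}$. Define $\tilde g$ like $g$, using $y1_B/q$ in place of $y$. Two independent edges through $v$ share another vertex with probability at most $k/n$. So $\tilde g(v)$ has mean $g(v)$ and variance at most $kq^{1-k}/n=kn^{-1/k}$. Hence for some $B$ of size $O(qn)$ we have $\|g-\tilde g\|_1\ll n^{-1/2k}$. Rounding the values of $y$ on $B$ to accuracy $n^{-2}$, we see that the dual functions have an $O(n^{-1/2k})$-net in $L^1$ of size $\exp(O(n^{1-1/k}\log n))$. We may take the net to consist of dual functions.

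Now let $|f|\leq1$, and put $\tilde f=f1_{B'}/q'$, where $B'$ is a random set of density $q'=n^{-1/4k}$. By Hoeffding's inequality, for each $g$ in the net we have $|\E(f-\tilde f)g|\leq n^{-1/8k}$ except with probability $O(\exp(-cn^{1-3/4k}))$. So for some $B'$ of size $O(q'n)$ this holds throughout the net, and then $\|f-\tilde f\|_\Box\leq n^{-1/8k}+O(n^{-1/2k}/q')$. After rounding, there are $e^{o(n)}$ possibilities for $\tilde f$. This proves the first assertion.

If $u\neq u'$ are peaks, then $J_u(u)\geq1-\eps_0$, while $|J_u(u')|\leq1-x_0+O(\eps_0)$ by~\eqref{tangent}. Thus $\|u-u'\|_\Box\gg1$, and the second assertion follows.
\end{proof}

Let $\cH_t$ be the space of multilinear polynomials of degree $t$, with the norm of $L^2(\T^V)$. This is the $\ell^2$ norm of the coefficients. Put $\beta_t=((t+1)(n-t))^{k/2}/n^k$. For $Q$ of degree $r$ and $\varphi\in\cH_t$, let $T_Q\varphi\in\cH_{t+r}$ be the multilinear part of $Q\varphi$, divided by $\beta_t\cdots\beta_{t+r-1}$. Then $T_{QQ'}=T_QT_{Q'}$. Write $\|Q\|_t$ for the operator norm of $T_Q$ on $\cH_t$.

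If $\varphi$ is a unit vector, let $\zeta\in\T^V$ be random with density $|\varphi|^2$. Discarding monomials decreases the norm, so by homogeneity
\begin{equation}\label{compress}
\|T_Q\varphi\|\leq\bigl(\E|Q(2\zeta)|^2\bigr)^{1/2}\prod_{l=t}^{t+r-1}(2^k\beta_l)^{-1}.
\end{equation}
Although $2\zeta$ has modulus $2$, multilinearity forces it to behave like a point of $\D^V$.

\begin{lemma}\label{toeplitz}
Suppose $p=t/n\in[1/3,2/3]$, put $\rho=2\sqrt{p(1-p)}$, and fix $\tau\in(0,1)$. With probability at least $1-e^{-\tau^2n+o(n)}$ there is a $y\in\D^V$ such that $\|y_j\|_2\leq\rho$ for all $j$ and $\|2\zeta-y\|_\Box\ll\tau$.
\end{lemma}
\begin{proof}
Fix $j$, a function $f$ on $V_j$ with $|f|\leq2$, and $b\in[-1,1]$. Compress multiplication by $\exp(2\tau\Re f(v)\zeta(v))$ to the span of $1$ and $\zeta(v)$. This gives a $2\times2$ matrix $A_v$, and
\[
\E\exp\Bigl(2\tau\Re\sum_{v\in V_j}f(v)\zeta(v)\Bigr)=\Bigl(\bigotimes_{v\in V_j}A_v\,\varphi,\ \varphi\Bigr).
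\]
Let $B=\operatorname{diag}(e^{\tau b/2},e^{-\tau b/2})$. Then $\bigotimes_{v\in V_j}B$ acts on $\cH_t$ as the scalar $e^{\tau b(n-2t)/2}$, and
\[
BA_vB=1+\tau\begin{pmatrix}b&\overline{f(v)}\\ f(v)&-b\end{pmatrix}+O(\tau^2).
\]
So the expectation is at most
\[
e^{-\tau b(n-2t)}\prod_v\|BA_vB\|\leq\exp\Bigl(\tau n\bigl(\E\sqrt{b^2+|f|^2}-b(1-2p)+O(\tau)\bigr)\Bigr).
\]

Except with probability $e^{-\tau^2n+o(n)}$, the cell containing $\zeta_j$ has probability at least $e^{-\tau^2n}$. Let $g$ be the conditional mean of $2\zeta_j$ on such a cell. Then $|g|\leq2$, and $\|2\zeta_j-g\|_\Box=o(1)$ on the cell. Jensen's inequality on the cell gives, for all $f$ and $b$ as above,
\[
\Re\E fg\leq\E\sqrt{b^2+|f|^2}-b(1-2p)+O(\tau).
\]
First take $b=0$, with $f=\bar g/|g|$ where $|g|>1$ and $f=0$ elsewhere. This gives $\|(|g|-1)_+\|_1\ll\tau$. Next take $b=1-2p$ and $f=\bar g$. Then $X=\|g\|_2^2+b^2$ satisfies $X\leq\sqrt X+O(\tau)$, so $\|g\|_2^2\leq\rho^2+O(\tau)$. We obtain $y_j$ by multiplying $g/\max(1,|g|)$ by a factor $1-O(\tau)$.
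\end{proof}

\begin{corollary}\label{bounded}
Let $Q$ be a product of at most $\delta^{-8}$ forms $\alpha\Lambda+\alpha'J_u$, with $|\alpha|,|\alpha'|\leq1$. If $|n-2t|\leq\delta^3n+2$ then
\[
\|Q\|_t\leq\max\bigl\{|Q(y)|:|y|\leq1+\delta^6,\ \|y_j\|_2\leq1\text{ for all }j\bigr\}+o(1).
\]
\end{corollary}
\begin{proof}
Apply~\eqref{compress} and Lemma~\ref{toeplitz}, and let $\tau\to0$ slowly. Each $2^k\beta_l$ is $\rho^k+o(1)$. Now replace $y$ by $y/\rho$, noting that $1/\rho\leq1+\delta^6$.
\end{proof}

\section{An entropy bound for the outer factors}\label{entropy}

We identify a convex combination $F$ of $\Lambda$ and $J$ with the corresponding pairwise uniform measure, so that $F(1_A)$ is the mass of the edges inside $A$.

\begin{lemma}\label{bregman}
Let $F_1,\dots,F_t$ be convex combinations of $\Lambda$ and $J$. Let $A$ have $t$ vertices in each part, and suppose $F_i(1_A)\leq a$ for all $i$, where $a\geq3^{-k}$. Then $[z^A]F_1\cdots F_t\leq e^{o(n)}(a/e^k)^t$. In particular $\langle F_1\cdots F_n\rangle\leq e^{o(n)}$.
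\end{lemma}
\begin{proof}
The coefficient is the sum of $\prod F_i(\e^i)$ over ordered partitions $(\e^1,\dots,\e^t)$ of $A$ into edges. Take independent uniform $\tau_1,\dots,\tau_t\in[0,1]$. In decreasing order of $\tau_i$, sample $\e^i$ from $F_i$ conditioned to lie in the uncovered part of $A$. This produces a given partition with probability $\prod F_i(\e^i)/F_i(1_{A_i})$, where $A_i=\bigcup_{\tau_l\leq\tau_i}\e^l$. These probabilities sum to at most $1$.

Fix the partition. The edges which meet $\e^i$, or contain two vertices of one $\e^l$, have mass at most $k^2/n$. Given $\tau_i$, any other edge inside $A$ lies in $A_i$ with probability $\tau_i^k$. Hence
\[
\E\log F_i(1_{A_i})\leq\int_0^1\log(a\tau^k+k^2/n)\,d\tau=\log a-k+o(1).
\]
By Jensen's inequality, $\E\prod F_i(1_{A_i})^{-1}\geq e^{-o(n)}(e^k/a)^t$, and the lemma follows.
\end{proof}

In the next two statements the constants in the conclusion may depend on those in the hypotheses. Call a polynomial \emph{short} if it has degree $m'\leq2\delta^8n$ and is $\preceq e^{O(\delta^8n)}(\Lambda+J)^{m'}$.

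\begin{proposition}\label{transfer}
Suppose $F\preceq(1+O(\delta^{12}))F_*$, where $F_*$ is a convex combination of $\Lambda$ and $J$. Let $Q'$ be short of degree $m'$, and let $Q=F^{M-m'}Q'$, where $m'\leq M\leq n/4$ and $n-M=2t$. Then
\[
|\langle F^{2t}Q\rangle|\leq e^{O(\delta^{12}n)}\|Q\|_t+e^{-\delta^8n}.
\]
\end{proposition}
\begin{proof}
Write $F^t$ as $\sum_AP(A)z^A$ plus monomials that are not multilinear. Then
\[
[z^V]F^{2t}Q=\sum_{A\cap A'=\emptyset}P(A)P(A')\,[z^{V\setminus(A\cup A')}]Q.
\]
Put $p=t/n$, and call $A$ \emph{typical} if $F_*(1_A)\leq p^k+C_1\delta^{12}$, where $C_1$ is a large constant.

For typical $A$, Lemma~\ref{bregman} gives $|P(A)|\leq e^{O(\delta^{12}n)}(t!/n^t)^k$. Let $\varphi=\sum_{A\text{ typical}}P(A)z^A$. By Cauchy--Schwarz, the terms with both $A$ and $A'$ typical contribute to $\langle F^{2t}Q\rangle$ at most
\begin{align*}
&\Bigl(\frac{n^n}{n!}\Bigr)^k\|\varphi\|^2\|Q\|_t\prod_{l=t}^{n-t-1}\beta_l\\
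&\qquad\leq e^{O(\delta^{12}n)}\|Q\|_t\biggl(\frac{n^n}{n!}\binom nt\frac{t!^2}{n^{2t}}\cdot\frac{(n-t)!}{t!\,n^M}\biggr)^k.
\end{align*}
The last bracket equals $1$.

For the other terms put $H=(\Lambda+J)/2$, and take absolute values. They contribute at most $e^{O(\delta^8n)}$ times the part of $\langle F_*^{n-m'}H^{m'}\rangle$ coming from ordered partitions $(\e^1,\dots,\e^n)$ in which $\e^1\cup\dots\cup\e^t$ is atypical. The whole of $\langle F_*^{n-m'}H^{m'}\rangle$ is at most $e^{o(n)}$, and its weights are symmetric in the first $n-m'$ edges. So it is enough to prove the following, for any given constant $K$ and a suitable $C_1$. \emph{For each fixed partition, the union $A$ of a random $t$ of the first $n-m'$ edges is atypical with probability at most $e^{-K\delta^8n+o(n)}$.}

Select these edges independently with probability $q=t/(n-m')$ instead, and let $\xi$ be the indicator function of their union. Conditioning on selecting exactly $t$ costs a factor of at most $n+1$. The coordinates of each $\xi_j$ are independent. Outside an event of the permitted probability, the cell of each $\xi_j$ has probability at least $e^{-K\delta^8n}$. Let $g_j$ be the conditional mean of $\xi_j$ on that cell, and $\mu_j$ its unconditional mean. Hoeffding's lemma gives
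\[
\E\exp\sum_vf(v)(\xi_j(v)-\mu_j(v))\leq\exp\sum_vf(v)^2/8
\]
for real $f$. Taking $f=4(g_j-\mu_j)$ and applying Jensen's inequality on the cell, we get $2\|g_j-\mu_j\|_2^2\leq K\delta^8$. Also $\|\mu_j-q\|_2^2\leq m'/n\leq2\delta^8$. By Lemma~\ref{local},
\[
|E(\xi)|\leq|E(g)|+o(1)\ll_K\delta^{12}.
\]
When exactly $t$ edges are selected, $F_*(\xi)\leq p^k+|E(\xi)|$, so $A$ is typical.
\end{proof}

\begin{corollary}\label{short}
Let $Q$ be short of degree $m'$, with $n-m'$ even. Then
\[
|\langle\Lambda^{n-m'}Q\rangle|\leq e^{O(\delta^{12}n)}\sup_z|Q(z)|+2e^{-\delta^8n},
\]
where $z$ runs over the points with $|z|\leq2$ that lie within cut distance $O(\delta^4)$ of $\D^V$.
\end{corollary}
\begin{proof}
Apply Proposition~\ref{transfer} with $M=m'$. The product in~\eqref{compress} is $e^{O(\delta^{24}n)}$, and $|Q(2\zeta)|\leq e^{O(\delta^8n)}$ always. Now use Lemma~\ref{toeplitz}, with $\tau$ a large constant multiple of $\delta^4$.
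\end{proof}

\section{Minor arcs}\label{minor}

Let $m=m(\delta)$ be the least integer $m\geq\delta^8n$ with $m+\ell\equiv n\pmod2$, and recall that $I=\lfloor\delta^{10}n\rfloor$. For a peak $u$ define
\[
S_u^\delta=\sum_{i\leq I}\binom miJ_u^{m-i}E_u^i,\qquad X_u(\delta)=\langle\Lambda^{n-\ell-m}J^\ell S_u^\delta\rangle.
\]
The polynomial $S_u^\delta$ imitates $\Lambda^m$ near $u$ and is small elsewhere.

\begin{lemma}\label{filter}
Suppose $\eps(u)\leq\delta^3$, $|z|\leq2$, $y\in\D^V$ and $\|z-y\|_\Box\ll\delta^4$. If $y$ is near $u$ then $|\Lambda(z)^m-S_u^\delta(z)|\leq e^{-I/2}$. Otherwise $|S_u^\delta(z)|\leq e^{-I}$.
\end{lemma}
\begin{proof}
Put $x=x_u(y)$. By~\eqref{tangent}, $|J_u(z)|\leq1-x+O(\delta^3)$. If $x\leq x_1$ then also $|E_u(z)|\leq x/4+O(\delta^3)$ by~\eqref{quarter}. Hence
\[
|\Lambda(z)^m-S_u^\delta(z)|\leq2^{-I}\bigl(|J_u(z)|+2|E_u(z)|\bigr)^m\leq2^{-I}e^{O(\delta^{11}n)}.
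\]
If $x>x_1$ then $|S_u^\delta(z)|\leq(1-x_1/2)^{m-I}3^I\sum_{i\leq I}\binom mi\leq e^{-x_1m/4}$, because $I/m\leq\delta^2$.
\end{proof}

\begin{proposition}\label{separate}
We have
\[
\langle\Lambda^{n-\ell}J^\ell\rangle=\sum_{u\colon\eps(u)\leq\delta^3}X_u(\delta)+O(e^{-c\delta^{11}n}).
\]
Moreover, if $\delta/2\leq\delta'\leq\delta$ and $\eps(u)\leq\delta'^3$, then $X_u(\delta)=X_u(\delta')+O(e^{-c\delta^{10}n})$.
\end{proposition}
\begin{proof}
There are $e^{o(n)}$ peaks, so $Q=J^\ell\bigl(\Lambda^m-\sum_{\eps(u)\leq\delta^3}S_u^\delta\bigr)$ is short. Let $z$ and $y$ be as in Lemma~\ref{filter}. If $y$ is near one of the peaks in the sum, it is near no other, and $|Q(z)|\leq e^{-I/2+o(n)}$. If it is near none of them, then $|\Lambda(y)|<1-\delta^3/(k+1)$ by~\eqref{nearpeak}. In that case $|\Lambda(z)|\leq1-c\delta^3$, so $|Q(z)|\leq e^{-c\delta^{11}n}$. Corollary~\ref{short} gives the first assertion.

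For the second take $Q=J^\ell\bigl(S_u^\delta-\Lambda^{m(\delta)-m(\delta')}S_u^{\delta'}\bigr)$. Since $|\Lambda(z)|\leq1+O(\delta^4)$, Lemma~\ref{filter} gives $|Q(z)|\leq e^{-c\delta^{10}n}$ whether or not $y$ is near $u$. Apply Corollary~\ref{short} again.
\end{proof}

\begin{proposition}\label{taylor}
If $\eps(u)\leq\delta^{15}$ then $X_u(\delta)=\fS_\ell(u)+O(2^{-I})$.
\end{proposition}
\begin{proof}
Put $N=n-\ell$ and $F_s=J_u+sE_u=(1-s)J_u+s\Lambda$. Consider the polynomial
\[
g(s)=\sum_{i\leq I}\binom mis^i\langle F_s^{N-m}J_u^{m-i}E_u^iJ^\ell\rangle.
\]
We have $g(1)=X_u(\delta)$, and $g(s)\equiv\langle F_s^NJ^\ell\rangle$ modulo $s^{I+1}$. So the Taylor polynomial of $g$ of order $I$ at $0$ takes the value $\fS_\ell(u)$ at $1$. By Taylor's theorem it suffices to bound, for $0\leq s\leq1$,
\[
\frac{g^{(I+1)}(s)}{(I+1)!}=\sum_{0\leq h\leq i\leq I}\binom mi\binom ih\binom{N-m}{I+1-h}s^{i-h}\langle F_s^{N-b-q}J_u^bE_u^qJ^\ell\rangle.
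\]
Here $b=m-i$ and $q=I+1+i-h$, so $I<q\leq2I+1$. The product of the binomial coefficients is at most
\[
\frac{n^q}{h!\,(i-h)!\,(I+1-h)!}\leq\frac{(3n)^q}{q!}\leq(9\delta^{-10})^q.
\]
We claim that
\begin{equation}\label{claim}
|\langle F_s^{N-b-q}J_u^bE_u^qJ^\ell\rangle|\leq(C\delta^{21/2})^q.
\end{equation}
Given this, the sum is at most $(I+1)^2(C\delta^{1/2})^I$, and the proposition follows.

Choose $M\equiv n\pmod2$ with $|M-\delta^3n|\leq1$. We apply Proposition~\ref{transfer} with $F=F_s$ and $Q'=J_u^bE_u^qJ^\ell$. Sharing out the factors as evenly as possible, write $Q$ as $J^\ell$ times a product of $q$ pieces
\[
F_s^rJ_u^{r'}E_u,\qquad r\asymp\delta^{-7},\quad r'\asymp\delta^{-2}.
\]
We bound each piece by Corollary~\ref{bounded}. Evaluate it at $uy$, where $|y|\leq1+\delta^6$ and $\|y_j\|_2\leq1$, and put $x=1-|J(y)|$. By~\eqref{tangent} and Lemma~\ref{local},
\[
|J_u|\leq1-x+O(\delta^{15}),\qquad|E_u|\ll x^{3/2}+\delta^{15/2}x^{1/2}+\delta^{15}.
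\]
If $x\leq x_0$ then $|F_s|\leq1-3x/4+O(\delta^{15})$ by~\eqref{quarter}, so the piece is
\[
\ll e^{-3rx/4}\bigl(x^{3/2}+\delta^{15/2}x^{1/2}+\delta^{15}\bigr)\ll r^{-3/2}+\delta^{15/2}r^{-1/2}+\delta^{15}\ll\delta^{21/2}.
\]
If $x>x_0$ then $|F_s|\leq1+O(\delta^6)$ and $|J_u|\leq1-x_0/2$. The piece is then at most $\exp(C\delta^{-1}-c\delta^{-2})\leq\delta^{21/2}$.

The factor $J^\ell$ has norm $O(1)$ by the same corollary. Since $T_Q$ is the composite of the operators of the pieces, $\|Q\|_t\leq(C\delta^{21/2})^q$. As $q\asymp\delta^{10}n$, Proposition~\ref{transfer} gives~\eqref{claim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{decomposition}]
Apply the first part of Proposition~\ref{separate} with $\delta^5$ in place of $\delta$. This gives the sum of $X_u(\delta^5)$ over the peaks of defect at most $\delta^{15}$. For each of these peaks, $O(\log(1/\delta))$ applications of the second part replace $X_u(\delta^5)$ by $X_u(\delta)$. Proposition~\ref{taylor} then replaces $X_u(\delta)$ by $\fS_\ell(u)$. Every error is exponentially small, and there are $e^{o(n)}$ peaks.
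\end{proof}

\section{End of the argument}

\begin{proof}[Proof of Theorem~\ref{general}]
By stability we may choose $\delta$ so that every peak of defect at most $\delta^{15}$ shares its cluster with a character. Such a peak has defect $0$, so it is itself a character. Conversely every character lies in some cluster. If two characters $\gamma,\gamma'$ share a cluster, then~\eqref{quarter} with $\eps=0$ gives $x_\gamma(\gamma')=0$, so they agree in $\Gamma$. The peaks in Theorem~\ref{decomposition} therefore represent $\Gamma$.

For a character $u$ we have $J_u(z)=J(\bar uz)$ and $\Lambda(z)=\Lambda(\bar uz)$. Hence $\fS_0(u)=\bar u^V\fS_0(\one)=\fS_0(\one)$, by admissibility. Proposition~\ref{singular} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{queens} and~\ref{linear}]
Let $G=\Z/n\Z$. Choose $N$ divisible by $(k-1)!$ and by all nonzero minors of the coefficient matrices of $(\psi_1^r,\dots,\psi_k^r)$, for $1\leq r\leq k-2$. Let $\lambda$ be the law of $(\psi_1(x),\dots,\psi_k(x))$ for uniform $x\in G^d$. It is pairwise uniform, and the number we seek is $n^{dn}\Pi(\lambda)$.

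We first check stability. Fix $j$, and replace $x$ by $x+\sum_{i\neq j}h_i$, with $h_i$ uniform in $\ker\psi_i$. The $i$th factor of $\Lambda(y)$ does not depend on $h_i$, and each $\psi_j(h_i)$ is uniform in $G$. So $k-1$ applications of Cauchy--Schwarz give $|\Lambda(y)|\leq\|y_j\|_{U^{k-1}}$ for $y\in\D^V$, where $U^{k-1}$ is the Gowers norm.

A \emph{polynomial phase} of degree at most $r$ is a $\T$-valued function whose $(r+1)$-fold multiplicative derivatives all equal $1$. We use the following result~\cite[Theorem~1.1]{ET12}. \emph{Let $f$ be a function on a finite abelian group with $|f|\leq1$ and $\|f\|_{U^{k-1}}\geq1-\eta$. Then $f$ is within $\kappa_k(\eta)$ in $L^1$ of a polynomial phase of degree at most $k-2$, where $\kappa_k(\eta)\to0$ as $\eta\to0$ uniformly in the group. If $\eta=0$ then $f$ is such a phase.}

Thus if $|\Lambda(y)|$ is close to $1$, each $y_j$ is close to such a phase $\gamma_j$. The phase $\prod_j\gamma_j\circ\psi_j$ on $G^d$ is then close to a constant. But a phase of degree at most $r$ at $L^2$ distance less than $2^{1-r}$ from a constant is constant. This is clear for $r=1$, and for larger $r$ induction shows that its derivatives are constant, which reduces to the case $r=1$. After rotating $\gamma_1$, therefore, $\gamma$ is a character. This proves stability. It also shows that every character consists of phases of degree at most $k-2$.

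Since $(k-2)!$ is invertible modulo $n$, these phases are constant multiples of $\exp\bigl(2\pi i\sum_{r=1}^{k-2}c_rx^r/n\bigr)$ with $c_r\in G$. Indeed the top derivative is multiadditive, so we may remove the leading term and induct. For the same reason, a polynomial of degree at most $k-2$ that vanishes on $G^d$ has zero coefficients. Hence
\[
\Gamma\cong\bigoplus_{r=1}^{k-2}\Bigl\{c\in G^k:\sum_jc_j\psi_j^r=0\Bigr\},
\]
which has order $n^D$. For $r\leq k-2$ we have $\sum_{x=0}^{n-1}\binom xr=\binom n{r+1}\equiv0\pmod n$. So $\sum_{x\in G}x^r=0$, and $\lambda$ is admissible.

Finally $\P(\e_U=\e'_U)=n^{-\operatorname{rank}(\psi_j:j\in U)}$, and $\sum_{i\geq3}(-1)^{i+1}\binom ai=\binom{a-1}2$ for $a\geq1$. Thus $\theta=\theta_0+O(1/n)$, and Theorem~\ref{general} gives the count.

When $d=2$, the maximal minors of the $r$th coefficient matrix are Vandermonde determinants. Up to sign they are products of binomial coefficients $\binom ri$ and determinants $\det(\psi_i,\psi_j)$. They are therefore units for the stated $N$, which is all that the argument needs. The $r$th summand of $\Gamma$ has order $n^{k-r-1}$, so $D=\binom{k-1}2$. For the forms $x,y,x+y,x-y$ we have $N=12$ and $n!\,T(n)=n^{2n}\Pi(\lambda)$, which gives Theorem~\ref{queens}.
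\end{proof}

\begin{proof}[Proof of Theorem~\ref{difference}]
Let $k=\binom r2$, and let $\lambda$ be the law of $(x_ix_j^{-1})_{i<j}$ for uniform $x\in G^r$. It is pairwise uniform, and we seek $n^{rn}\Pi(\lambda)$.

Suppose $y\in\D^V$ and $|\Lambda(y)|\geq1-\eta$, with $\eta$ small. No factor of $\Lambda(y)$ other than $y_{ij}$ involves both $x_i$ and $x_j$. Fixing the other variables, we see that convolution with $y_{ij}$ has a singular value at least $1-\eta$. The squares of its singular values sum to at most $1$, and those arising from an irreducible representation are repeated according to its dimension. So $|\E y_{ij}\bar\chi_{ij}|\geq1-\eta$ for some homomorphism $\chi_{ij}\colon G\to\T$. It follows that $|\Lambda(\chi)|\geq1-O(\sqrt\eta)>0$, so the homomorphism $\prod\chi_{ij}(x_ix_j^{-1})$ on $G^r$ is trivial. This proves stability.

The case $\eta=0$ identifies $\Gamma$ with the group of flows on the complete graph $K_r$ taking values in the dual of $G^{\mathrm{ab}}$. Thus $|\Gamma|=|G^{\mathrm{ab}}|^{\binom{r-1}2}$. The hypothesis on $G$ is equivalent to the product of all its elements being trivial in $G^{\mathrm{ab}}$ (see~\cite{HP55,EMM22}), so $\lambda$ is admissible.

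Lastly $\P(\e_U=\e'_U)=n^{-\operatorname{rank}U}$, with rank taken in the graphic matroid of $K_r$. The sets of rank $2$ with at least three elements are the triangles. So $\theta=\binom r3/2+O(1/n)$, and Theorem~\ref{general} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{latin}]
Let $\lambda$ be uniform on the $n^2$ triples (row, column, symbol) of the square, so that $k=3$ and $\theta=1/2$. Fix a small absolute constant $\delta$. Grouping the peaks by the integer part of $\eps(u)n$ and using Lemma~\ref{welch}, we have
\[
\sum_{u\colon\eps(u)\leq\delta^{15}}e^{-\eps(u)n/3}\ll n.
\]
Theorem~\ref{decomposition} and Propositions~\ref{singular} and~\ref{otherpeaks} therefore give
\[
\langle\Lambda^{n-1}J\rangle=e^{-1/2}+O(n^{-1/2}).
\]
If the square has $Z$ partial transversals with $n-1$ cells, then the left side equals
\[
(n^n/n!)^3\,(n-1)!\,Z\,n^{-2(n-1)}n^{-3}=Z\,n^{n-2}/n!^2.
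\]
This proves the first assertion. Each transversal contains $n$ of these partial transversals, and each of them lies in at most one transversal. So there are at most $Z/n$ transversals.
\end{proof}

\end{document}
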